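\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calI}{\mathcal{I}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\CR}{\operatorname{CR}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\ve}{\varepsilon}

\title[Four-point connectivities of percolation]{The four-point connectivities of critical percolation and its conformal measure ensemble}
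\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the scaling limit of the probabilities that four points of the plane are joined in a prescribed way by the clusters of critical site percolation on the triangular lattice. These limits are the four-point functions of the conformal measure ensemble. Each is a convergent sum, over the modular group, of contour integrals of Virasoro conformal blocks with central charge $0$ against an explicit product of Gamma functions. More generally, we find the law of the loops that separate four points. The proof rests on a discrete holomorphic observable with values in the Kauffman bracket skein algebra.
\end{abstract}

\maketitle
\tableofcontents

\section{Synopsis}

Camia, Conijn and Kiss \cite{CCK} showed that the rescaled counting measures of critical percolation clusters converge to a conformally covariant family of measures, the conformal measure ensemble. Covariance fixes the two-point and three-point functions of the ensemble up to constants. It leaves the four-point functions undetermined, since these depend on a cross-ratio. They are the first bulk quantities that involve the whole spectrum of the conformal field theory of percolation. In this paper we compute them.

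\section{Introduction}

Conformal invariance of critical percolation on the triangular lattice was proved by Smirnov \cite{Smi}, and the full scaling limit of its interfaces was constructed by Camia and Newman \cite{CN}. Building on \cite{GPS}, Camia \cite{Cam} proved that all connection probabilities between points have conformally covariant limits. Ang, Cai, Sun and Wu \cite{ACSW} then established the value of the three-point constant predicted by Delfino and Viti \cite{DV}.

Less is known about four points. Camia and Feng \cite{CF} proved that a logarithm appears when points merge. Cai \cite{Cai} found the connectivities of four points on the boundary, and Jin, Sun and Wu \cite{JSW} derived two-point functions in the disc. At cluster weight $q=4$, certain bulk correlations can be read off the Gaussian free field \cite{CX}. The bulk four-point connectivities of percolation have been studied intensively in physics by the conformal bootstrap \cite{PRS,JS,HJS,NR}, and an exact formula for loop models was recently proposed in \cite{Full}. As far as we know, no formula for them has been proved.

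Our starting point is the observable of Khristoforov and Smirnov \cite{KS}, which is built from loop configurations with open strands. We close the strands by arcs passing above and below the plane and record the Kauffman bracket class of the resulting link. This class remembers how the loops separate the four points, and its expectation is still discrete holomorphic. In the scaling limit it satisfies the null-vector equations of \cite{BPZ}, with a monodromy prescribed by the skein relation. Solving this problem produces the conformal blocks.

Several ideas come from elsewhere. Holomorphic lattice observables with topological tails appear in \cite{IWWZ}. The use of topological correlators to recover the law of a multicurve goes back to the double-dimer model \cite{Ken,BC}. The relation between the monodromy of degenerate fields and curve operators is familiar in physics \cite{ILT}. The integral $\calI[1]$ below is a correlation function of the $c\le1$ Liouville theory of Ribault and Santachiara \cite{RS}, whose connection with loop models was proposed in \cite{IJS}. We do not compare our formulas term by term with the series of \cite{HJS,NR,Full}.

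\subsection{Definitions and main results}

Colour the hexagons dual to the triangular lattice $\eta\mathbb T$ red or blue, independently and with equal probability. We identify a point of $\CC$ with a hexagon containing it. Let $\pi^\eta$ be the probability of a red path from $0$ to the boundary of $[-1,1]^2$. For distinct $z_1,\dots,z_4$ put
\begin{align*}
P(1234)&=\lim_{\eta\to0}(\pi^\eta)^{-4}\,\PP(z_1,z_2,z_3,z_4\text{ lie in one red cluster}),\\
P(12|34)&=\lim_{\eta\to0}(\pi^\eta)^{-4}\,\PP(z_1,z_2\text{ lie in one red cluster and }z_3,z_4\text{ in another}).
\end{align*}
The corresponding limit for two points is $C_2|z_1-z_2|^{-5/24}$ \cite{Cam}. Set
\[
\calN=4C_2^2\prod_{i<j}|z_i-z_j|^{-5/72}.
\]

For $\tau$ in the upper half-plane $\HH$, let $\wp$ have periods $1,\tau$, and let
\begin{equation}\label{eq:y}
q=e^{i\pi\tau},\qquad y(u)=\frac{\wp(u)-\wp(\tau/2)}{\wp(1/2)-\wp(\tau/2)},\qquad t=y\Big(\frac{1+\tau}2\Big)=16q+O(q^2).
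\end{equation}
We choose $\tau$ so that $t=\frac{(z_1-z_2)(z_3-z_4)}{(z_1-z_3)(z_2-z_4)}$. A M\"obius map then sends the four points to $0,t,1,\infty$. The image under $y$ of a horizontal line defines a simple closed curve $s$ separating $z_1,z_2$ from $z_3,z_4$.

Let
\[
h(p)=\frac{3p^2}{8}-\frac1{24},\qquad h_\sigma=h(1/2)=\frac5{96},\qquad \Delta=2h_\sigma .
\]
For $p\notin\RR$, let $\calF_p=t^{h(p)}\big(1+\frac12h(p)t+\cdots\big)$ be the Virasoro conformal block \cite{BPZ} with central charge $0$, four external weights $h_\sigma$ and internal weight $h(p)$. We will see that it converges and extends to a holomorphic function $\calF_p(\tau)$ on $\HH$. Define
\begin{align}
B_p(\tau)&=|t|^{-5/36}|1-t|^{5/72}\,\calF_p(\tau)\calF_p(-\bar\tau),\notag\\
c(p)&=\frac{4\Gamma(1/3)}{3\Gamma(2/3)}\,16^{-2h(p)}\prod_{\pm}
\frac{\Gamma(\frac34\pm\frac{3p}4)\,\Gamma(\frac13\pm p)}{\Gamma(\frac14\pm\frac{3p}4)\,\Gamma(\frac23\pm p)},\label{eq:c}\\
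\calI[K](\tau)&=\frac12\int_{\RR+i}K(p)\,c(p)\,B_p(\tau)\,dp .\notag
\end{align}
Let $\Gamma_\infty\subset\Gamma_0(2)\subset SL_2(\ZZ)$ consist of the matrices whose lower left entry is zero, respectively even.

\begin{thm}\label{thm:main}
For all distinct $z_1,\dots,z_4\in\CC$,
\begin{align*}
P(1234)&=\frac{\calN}{2}\Big(\calI[1](\tau)-\sum_{\gamma\in\Gamma_\infty\backslash SL_2(\ZZ)}\calI\big[1+i\tan\pi p\big](\gamma\tau)\Big),\\
P(12|34)&=\frac{\calN}{2}\sum_{\gamma\in\Gamma_\infty\backslash\Gamma_0(2)}\calI\Big[\frac{-i\tan\pi p}{1+2\cos2\pi p}\Big](\gamma\tau).
\end{align*}
The integrals and the sums converge absolutely.
\end{thm}

We deduce this from a statement about \emph{loops}, the interfaces between red and blue. Suppose that no loop separates one of the four points from the other three. The loops that separate the points into two pairs are then all isotopic in $\Sigma=\hat\CC\setminus\{z_1,\dots,z_4\}$. Let $Z_k(\ell)$ be the limit of $(\pi^\eta)^{-4}$ times the probability that this happens with exactly $k\ge1$ such loops, of isotopy class $\ell$. Let $Z_\emptyset$ be the corresponding limit with no such loop.

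\begin{thm}\label{thm:loops}
For every $k\ge1$,
\begin{equation}\label{eq:Jk}
\sum_{j\ge0}\binom{k+2j}{j}Z_{k+2j}(s)=\calN\,\calI[e^{i\pi kp}](\tau),
\end{equation}
and
\begin{equation}\label{eq:J0}
Z_\emptyset+\sum_\ell\sum_{j\ge1}\binom{2j}{j}Z_{2j}(\ell)=\calN\,\calI[1](\tau).
\end{equation}
\end{thm}

Every class $\ell$ plays the role of $s$ for some $\gamma\tau$, and these relations can be inverted (see \eqref{eq:invert}). So Theorem \ref{thm:loops} determines all the $Z_k(\ell)$.

\subsection*{Organization of the paper}
Section \ref{sec:app} gives two applications. Section \ref{sec:prel} introduces the observable and the estimates we need, and Section \ref{sec:limit} finds its scaling limit. In Section \ref{sec:functional} we construct the linear functional with which the observable is tested. Section \ref{sec:blocks} derives the expansion in conformal blocks, and Section \ref{sec:constant} identifies its coefficient. The main theorems are proved in Section \ref{sec:proof}.

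\section{Applications}\label{sec:app}

\subsection{Moments of the conformal measure ensemble}
Let $(\mu_{\mathcal C})$ be the full-plane ensemble of \cite{CCK}, the limit of the counting measures of the red clusters multiplied by $\eta^2/\pi^\eta$. Write $dz$ for the limit of $\eta^2$ times counting measure on $\eta\mathbb T$.

\begin{cor}
Let $f_1,\dots,f_4$ be continuous, with disjoint compact supports. Then
\begin{align*}
\EE\sum_{\mathcal C}\prod_i\mu_{\mathcal C}(f_i)&=\int P(1234)\prod_if_i(z_i)\,dz_i,\\
\EE\sum_{\mathcal C\ne\mathcal C'}\mu_{\mathcal C}(f_1)\mu_{\mathcal C}(f_2)\mu_{\mathcal C'}(f_3)\mu_{\mathcal C'}(f_4)&=\int P(12|34)\prod_if_i(z_i)\,dz_i,
\end{align*}
with the integrands given by Theorem \ref{thm:main}.
\end{cor}

\begin{proof}
The lattice versions are immediate, and their right sides converge by bounded convergence. Only clusters of macroscopic diameter contribute on the left. Their measures converge in law \cite[Section 8]{CCK}, and their total mass in a bounded region has bounded moments of all orders \cite[Section 4.5]{CCK}.
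\end{proof}

\subsection{Crossing symmetry}
The left side of \eqref{eq:J0} does not refer to $s$ or to the labelling of the points. This gives an instance of the crossing symmetry conjectured in \cite{RS}.

\begin{cor}
The function $\int_{\RR+i}c(p)B_p(\tau)\,dp$ is invariant under $SL_2(\ZZ)$.
\end{cor}

\begin{rem}
The following formal checks are not used below. In the term $\gamma=1$ of $P(12|34)$ the integrand is odd in $p$, so one expects a sum of residues on the real axis. At $p=1/3$ we have $h=0$ and $c=1$, which gives the product of two two-point functions. At $p=1/2$ we have $2c(1/2)=(1.0220\ldots)^2$, the square of the Delfino--Viti constant. The pole at $p=2/3$ is cancelled by a zero of $c$. At $p=4/3$, where $2h=5/4$, the pole is double, in agreement with the logarithm of \cite{CF}.
\end{rem}

\section{Further notation and preliminaries}\label{sec:prel}

\subsection{The skein algebra}
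Let $A=e^{i\pi/3}$. The algebra $\calS$ is spanned by the isotopy classes of links in $\Sigma\times(-1,1)$, with stacking as the product, modulo three relations:
\begin{enumerate}
\item a crossing equals $A$ times one smoothing plus $A^{-1}$ times the other;
\item a trivial loop has value $-A^2-A^{-2}=1$;
\item a small horizontal loop around a puncture has value $0$.
\end{enumerate}
Since $-A^3=1$, framings are irrelevant. Since $A+A^{-1}=1$, every link in a ball has value $1$, and local knots can be removed.

The isotopy classes of curves that separate the punctures into pairs are denoted $\ell_v$, where $v=(a,b)\in\ZZ^2$ is primitive and defined up to sign. We take $\ell_{(1,0)}=s$, so that $\ell_{(a,b)}$ meets $s$ in $2|b|$ points. The empty link $1$ and the powers $\ell_v^k$ form a basis of $\calS$ \cite{BP}. Write $|v|=|a|+|b|$. A linear functional $\varphi$ on $\calS$ is \emph{tame} if $|\varphi(\ell_v^k)|\le C^{k|v|}$ for some $C$. When the punctures move, $\varphi$ is carried along by isotopy.

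Consider a ball with one end at the top and three ends $e_0,e_1,e_2$ in counterclockwise order on the equator. Let $\mathsf t_j$ be the tangle that joins $e_j$ to the top and joins the other two ends horizontally. In a suitable projection, one of these tangles is a crossing and the other two are its smoothings. So, for one of the two possible conventions in (1), which we now fix,
\begin{equation}\label{eq:three}
\mathsf t_0+e^{2\pi i/3}\mathsf t_1+e^{4\pi i/3}\mathsf t_2=0 .
\end{equation}
If the fourth end is at the bottom, the coefficients are conjugated.

\subsection{The observable}
Let $D$ be the plane, a disc or a half-plane containing the punctures, and colour the hexagons outside $D$ blue. Take four midpoints $x_1,\dots,x_4\in\overline D$ of edges of the hexagonal lattice, called \emph{legs}. Let $\omega$ be the symmetric difference of the set of interfaces with a fixed finite set of half-edges whose points of odd degree are the legs. The law of $\omega$ does not depend on this set. It consists of disjoint loops and two arcs that pair the legs. In a disc without legs, it is distributed like the interfaces of percolation.

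Choose an \emph{upper arc} $\alpha$ in $\Sigma\times[0,1)$ from $x_1$ to $x_2$, and a \emph{lower arc} $\alpha'$ in $\Sigma\times(-1,0]$ from $x_3$ to $x_4$. Both meet $\Sigma\times\{0\}$ only at their ends. Place $\omega$ in $\Sigma\times\{0\}$ and define, for tame $\varphi$,
\[
F^\eta_D=(\pi^\eta)^{-4}\,\EE\,\varphi(\omega\cup\alpha\cup\alpha').
\]
The arcs are dragged along when the legs and punctures move. Thus $F_D^\eta$ is a function on a covering space of the space of their positions.

An arc is \emph{short} if it is an unknotted arc over, or under, a disc without punctures. We allow a short arc to shrink to a point, and it is then erased. We also allow an upper leg to approach a lower leg, and legs to approach $\infty$ when $D=\CC$. All other marked points stay distinct. Such data are called \emph{admissible}. With both arcs erased and $D=\CC$, the limit of the observable will be
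\begin{equation}\label{eq:Y}
Y=\varphi(1)Z_\emptyset+\sum_{\ell}\sum_{k\ge1}\varphi(\ell^k)Z_k(\ell).
\end{equation}

\subsection{Consequences of RSW}

\begin{lemma}\label{lem:RSW}
On compact sets of admissible data the following hold.
\begin{enumerate}
\item[(i)] The functions $F_D^\eta$ are bounded and asymptotically equicontinuous in the legs.
\item[(ii)] $F_D^\eta-F_\CC^\eta\to0$, uniformly in $\eta$, as $\partial D$ recedes to infinity.
\end{enumerate}
Suppose next that $x_2$ approaches $z_4$, either alone or together with $x_1$ at a fixed ratio, and that $\alpha$ winds a bounded number of times. Then the bound in \textup{(i)} grows at most like a power of $|x_2-z_4|^{-1}$. The same holds for the lower legs.
\end{lemma}

\begin{proof}
Surround the punctures and the legs by small disjoint spherical discs, putting nearby legs in the same disc. Cover the rest of the sphere by finitely many smaller discs $B$. We require that the doubles $2B$ contain no legs and avoid certain balls $B(z_i,r)$ lying inside the discs of the punctures. Let $N$ be the total number of disjoint crossings of the annuli $2B\setminus B$ by $\omega$. It has exponential moments of all orders, uniformly in $\eta$ \cite{Aiz}.

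A loop that surrounds no marked point can be erased. So can a loop inside a disc of legs: it either slides off short arcs, or it encircles one vertical strand and gives the factor $-A^4-A^{-4}=1$. If a loop in the disc of a puncture surrounds that puncture, the class of the link is $0$.

Otherwise, what remains of $\omega$ can be cut into $O(1+N)$ pieces, each lying in one disc. In the disc of a puncture, a simple arc winds at most once up to isotopy. In a disc of legs, any spiralling is undone by sliding the vertical strands along the arcs at whose ends they stand. Putting the curves in minimal position, we obtain a diagram with $O(1+N)$ crossings and $O(1+N)$ intersections with $\ell_{(1,0)}$ and $\ell_{(0,1)}$. Resolving the crossings gives
\begin{equation}\label{eq:dom}
|\varphi(\omega\cup\alpha\cup\alpha')|\le C^{1+N}\prod_i\mathbf 1\{z_i\text{ has a monochromatic arm to }\partial B(z_i,r)\}.
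\end{equation}
The five factors are independent, and each arm has probability $O(\pi^\eta)$. This proves boundedness.

Moving a leg by $\ve$ changes $\omega$ along a path of length $O(\ve)$. Around this path there is an annulus without legs, of modulus at least $c\log(1/\ve)$. If $\omega$ crosses it at most once, the part of the link inside has at most two ends, so the class does not change. By RSW this fails with probability $O(\ve^c)$; when parity forces one crossing, explore that crossing first. Equicontinuity follows from \eqref{eq:dom} and Cauchy--Schwarz.

Part (ii) follows in the same way, because the classes in $D$ and in $\CC$ agree when a monochromatic circuit separates the data from $\partial D$.

For the last claim, use a bounded number of discs $B$ at each dyadic scale between $|x_2-z_4|$ and $1$. Distant scales are independent, so $\EE C^N$ grows like a power. The ratio of the shortened arm probability to $\pi^\eta$ also grows like a power.
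\end{proof}

\subsection{Additional preliminaries}\label{ssec:CLE}
For a loop $\ell$, let $\CR(\ell,z)$ be the conformal radius at $z$ of the component of $\hat\CC\setminus\ell$ containing $z$. We use the following results.

\emph{Scaling limit} \cite{Smi,CN}. The loops converge to nested $\mathrm{CLE}_6$, together with their complementary components. With finitely many changes of boundary colour, the arcs converge jointly with the loops, and each arc is locally $\mathrm{SLE}_6$. The limit is conformally invariant and has the domain Markov property. In the plane it is M\"obius invariant \cite{GMQ}.

\emph{One point} \cite{SSW}. The logarithms of the conformal radii of the successive loops around a point form a random walk. Its steps $-\xi$ have a density and satisfy
\begin{equation}\label{eq:SSW}
\EE e^{-\lambda\xi}=\frac1{2\cos\pi p}\quad\text{for }\lambda=-2h(p)>-\Delta,\qquad \PP(e^{-\xi}<\ve)\sim\text{const}\cdot\ve^\Delta .
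\end{equation}

\emph{Three points} \cite{ACSW}. In the plane, let $\ell_i$ be the outermost loop that separates $z_i$ from the other two of $z_1,z_2,z_3$. For $\lambda_i>-\Delta$,
\begin{equation}\label{eq:ACSW}
\begin{split}
\EE\prod_i\CR(\ell_i,z_i)^{\lambda_i}&=C(\lambda_1,\lambda_2,\lambda_3)\prod_{i<j}|z_i-z_j|^{\lambda_i+\lambda_j-\lambda_k},\\
C(\lambda_1,\lambda_2,\lambda_3)&=\prod_{\pm,\pm}\hat\Upsilon(P_1\pm P_2\pm P_3)\prod_i\mathfrak n(\lambda_i).
\end{split}
\end{equation}
Here $k$ is the third index, $\lambda_i=\frac1{12}-2P_i^2$, and $\mathfrak n$ is a function of one variable whose form we will not need. The even function $\hat\Upsilon$ is Zamolodchikov's $\Upsilon$ function with shifted argument. With $\beta=\sqrt{2/3}$,
\begin{equation}\label{eq:Ups}
\log\hat\Upsilon(x)=\int_0^\infty\Big(x^2e^{-r}-\frac{\sinh^2(xr/2)}{\sinh(\beta r/2)\sinh(r/2\beta)}\Big)\frac{dr}r .
\end{equation}

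The next lemma is a version of the coupling argument of \cite{GPS,Cam}. Let $z_1,\dots,z_n\in D$, and let any legs lie on $\partial D$. Given $\ve=(\ve_i)$, erase each loop that surrounds $z_i$, surrounds no other marked point, and has $\CR(\ell,z_i)<\ve_i$. Let $X_\ve$ be a fixed function $X$ of what remains. Assume that, for some small $r$:
\begin{itemize}
\item $X=0$ if a remaining loop inside $B(z_i,r)$ surrounds $z_i$;
\item otherwise $X$ does not depend on the interior of any monochromatic circuit around $z_i$ in $B(z_i,r)$ that is connected to $\partial B(z_i,r)$;
\item $|X|$ is dominated by a variable of bounded second moment that depends only on the hexagons outside these balls;
\item for $\ve_i>0$, the variable $X_\ve$ converges in law together with the loops.
\end{itemize}

\begin{lemma}\label{lem:arm}
For a constant $a_0>0$, the limits
\[
\langle X\rangle_{z_1,\dots,z_n}:=\lim_{\eta\to0}(\pi^\eta)^{-n}\EE X_0=\lim_{\ve\to0}\prod_i(a_0\ve_i^\Delta)^{-1}\,\EE^{\mathrm{CLE}}X_\ve
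\]
exist and agree. They are locally uniform in the marked points.
\end{lemma}

\begin{proof}
Let $E_i(\ve)$ be the event that no remaining loop in $B(z_i,r)$ surrounds $z_i$. Condition on it and on the outermost loop $\ell$ around $z_i$ in this ball. If there is no such loop, use the hexagon of $z_i$ instead. Except with conditional probability $O(\ve_i^c)$, the loop $\ell$ lies in $B(z_i,\sqrt{\ve_i})$. Indeed, otherwise arms of both colours cross from scale $\ve_i$ to scale $\sqrt{\ve_i}$.

The hexagons bordering $\ell$ from outside are red or blue with equal probability. Suppose they are red. The remaining conditioning is the increasing event that they are joined to $\partial B(z_i,r)$ in red.

By FKG, we can sample the conditional laws for $\ve$ and for $0$ from the inside out, both above a common unconditioned configuration. With probability $1-O(\ve_i^c)$, the latter has a red circuit in $B(z_i,r)\setminus B(z_i,\sqrt{\ve_i})$. Outside the innermost such circuit the two conditional laws coincide. Hence
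\[
\EE\Big[X_\ve\,\Big|\,\bigcap_iE_i(\ve)\Big]-\EE\Big[X_0\,\Big|\,\bigcap_iE_i(0)\Big]\to0\quad\text{as }\ve\to0,
\]
uniformly in small $\eta$.

Apply this also to the event that no remaining loop surrounds $0$ in $[-1,1]^2$. For $\ve=0$ its probability is $\pi^\eta$. By \eqref{eq:SSW}, its limit for $\ve>0$ is asymptotic to $a_0\ve^\Delta$. Dividing eliminates the probabilities of the $E_i$, and the lemma follows.
\end{proof}

Conformal radii transform by $|f'|$ under a conformal map $f$. So for conformally invariant $X$, the bracket $\langle X\rangle$ is covariant with exponent $\Delta$ at each point. By \eqref{eq:dom}, the lemma applies to $\varphi(\omega\cup\alpha\cup\alpha')$. In particular the $Z_k(\ell)$ exist, and
\begin{equation}\label{eq:summable}
\sum_{v,k}C^{k|v|}Z_k(\ell_v)<\infty\quad\text{for every }C.
\end{equation}

\section{Scaling limit of the observable}\label{sec:limit}

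\begin{prop}\label{prop:limit}
As $\eta\to0$, $F^\eta_\CC$ converges to a continuous function $F$. It is holomorphic in $x_1,x_2$ and antiholomorphic in $x_3,x_4$. It is M\"obius covariant, with weights $(h_\sigma,h_\sigma)$ at the punctures and weight $0$ at the legs. For $\{j,j'\}=\{1,2\}$ it satisfies, as a distribution,
\begin{equation}\label{eq:BPZ}
\calD_jF:=\Big[\frac32\partial_{x_j}^2+\frac{\partial_{x_{j'}}}{x_{j'}-x_j}+\sum_i\Big(\frac{\partial_{z_i}}{z_i-x_j}-\frac{h_\sigma}{(z_i-x_j)^2}\Big)\Big]F=0 .
\end{equation}
The same equations hold in the variables $\bar x_3,\bar x_4,\bar z_i$.
\end{prop}

\begin{proof}
\emph{Step 1: discrete holomorphicity.} Fix a vertex $v$ of the hexagonal lattice away from the other marked points. Let $m_0,m_1,m_2$ be the adjacent midpoints, in counterclockwise order.

Whichever of them is $x_1$, the restriction of $\omega$ to the complement of the three half-edges at $v$ has the same law. This restriction reaches either one or three of the $m_j$, and together with $x_1$ it determines $\omega$. In the first case, the three choices of $x_1$ give isotopic links. In the second case, they give the tangles $\mathsf t_0,\mathsf t_1,\mathsf t_2$. By \eqref{eq:three}, in both cases
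\[
\sum_j(m_j-v)\,F^\eta_D\big|_{x_1=m_j}=0 .
\]
Summing over $v$ shows that discrete contour integrals vanish. By Lemma \ref{lem:RSW} and Morera's theorem, as in \cite{Smi,KS}, every subsequential limit is holomorphic in $x_1$. The points where $x_1$ meets a lower leg, or where a short arc shrinks, are removable singularities. The other legs are treated in the same way, with conjugated coefficients for $x_3,x_4$.

\emph{Step 2: convergence.} Let $D$ be a disc or a half-plane. If all legs are on $\partial D$, then $\omega$ is the set of interfaces for alternating boundary colours. In that case $F_D^\eta$ converges, by Lemma \ref{lem:arm}, to a continuous and conformally covariant limit.

By Step 1 and equicontinuity up to $\partial D$, these boundary values determine every subsequential limit. So $F_D^\eta$ converges for all positions of the legs. The limit $F_D$ inherits continuity and covariance under M\"obius maps between such domains.

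By Lemma \ref{lem:RSW}(ii), $F_\CC^\eta$ converges to $F=\lim_{D\uparrow\CC}F_D$. This limit is covariant under translations, rotations and dilations.

\emph{Step 3: the differential equations.} Take $D=\HH$ and real legs. Explore the arc from $x_1$ until it leaves a small half-disc. Let $g_r$ be its Loewner maps, driven by $W_r$, which is $\sqrt6$ times a Brownian motion. The explored part can be lifted into $\alpha$, and the loops it cuts off are trivial. So the Markov property and Lemma \ref{lem:arm} show that
\[
\prod_i|g_r'(z_i)|^\Delta\,F_\HH\big(W_r,g_r(x_2),g_r(x_3),g_r(x_4);g_r(z)\big)
\]
is a martingale. Hence $F_\HH$ is a distributional solution of the associated generator equation (see, e.g., \cite{Dub}):
\[
\Big[\frac32\partial_{x_1}^2+\sum_{j\ge2}\frac{\partial_{x_j}}{x_j-x_1}+\sum_{w\in\{z_i,\bar z_i\}}\Big(\frac{\partial_w}{w-x_1}-\frac{h_\sigma}{(w-x_1)^2}\Big)\Big]F_\HH=0 .
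\]
Test this against a smooth function of $z$, and replace $x_3,x_4$ by $\bar x_3,\bar x_4$. The left side is then holomorphic in $(x_1,x_2,\bar x_3,\bar x_4)$ and has vanishing boundary values. So the equation holds for legs in $\HH$.

Now translate all points by $iL$ and let $L\to\infty$. The terms involving $\bar x_3,\bar x_4,\bar z_i$ disappear, and we obtain $\calD_1F=0$. The other three equations follow in the same way.

\emph{Step 4: special conformal maps.} Let $\calL_m=\sum_w\big(w^{m+1}\partial_w+(m+1)h_ww^m\big)$. The sum is over $w\in\{x_1,x_2,z_1,\dots,z_4\}$, with $h_w=0$ for legs and $h_w=h_\sigma$ for punctures. Step 2 gives $\calL_{-1}F=\calL_0F=0$.

Put $G=\calL_1F$. Since $[\calD_j,\calL_1]=4x_j\calD_j+3\calL_{-1}$, we have
\[
\calD_jG=0,\qquad\calL_{-1}G=0,\qquad\calL_0G=\mu G\quad\text{with }\mu=1.
\]
For a short arc near $\infty$, the functions $F$ and $G$ are holomorphic in $(1/x_1,1/x_2)$ at the origin.

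Suppose $G\neq0$, and let $G_nx_1^{-n}$ be its leading term as $x_1\to\infty$. The terms of order $x_1^{-n-2}$ in $\calD_1G=0$, combined with the other two equations, give $3n^2-n-2\mu=0$. Hence $n=1$. The coefficient $G_1$ satisfies the same three equations with the single leg $x_2$ and $\mu=2$. Its leading power of $x_2^{-1}$ must then be $-1$ or $4/3$. This contradicts holomorphicity at $x_2=\infty$.

Thus $\calL_1F=0$ on the sheets obtained from short arcs, which are the only ones we use. The antiholomorphic identity is proved in the same way.
\end{proof}

\section{A functional on the skein algebra}\label{sec:functional}

Define the Chebyshev polynomials by $T_k(X+X^{-1})=X^k+X^{-k}$. The functional below is a matrix element in a representation by difference operators, of the kind used in \cite{MP}. Property (iii) is suggested by the theta bases of \cite{Bou}.

\begin{prop}\label{prop:phi}
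For $\im p>0$ there is a tame functional $\varphi_p$, holomorphic and $2$-periodic in $p$, with the following properties. All bounds are locally uniform in $p$.
\begin{enumerate}
\item[(i)] $\varphi_p(1)=1$ and $\varphi_p(sL)=\varphi_p(Ls)=2\cos(\pi p)\,\varphi_p(L)$ for all $L\in\calS$.
\item[(ii)] $\varphi_p$ is invariant under the Dehn twist about $s$, and $|\varphi_p(\ell_{(a,b)}^k)|\le C^{k|b|}$ for $b\ne0$.
\item[(iii)] If $b\ne0$ and $k\ge1$, then $\varphi_p(T_k(\ell_{(a,b)}))\to0$ as $\im p\to\infty$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $Q=A^2$, and let $s_1,s_2,s_3$ be the curves of slopes $(1,0),(0,1),(1,1)$. With a suitable orientation of the slopes, \cite{BP} shows that $\calS$ is presented by these generators and the relations
\begin{gather*}
Qs_is_{i+1}-Q^{-1}s_{i+1}s_i=(Q^2-Q^{-2})s_{i+2}\qquad(i\bmod3),\\
Qs_1s_2s_3=Q^2s_1^2+Q^{-2}s_2^2+Q^2s_3^2-(Q+Q^{-1})^2 .
\end{gather*}
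Moreover, whenever $\det(u,v)=1$,
\begin{equation}\label{eq:Farey}
\begin{split}
\ell_u\ell_v&=Q\ell_{u+v}+Q^{-1}\ell_{u-v},\\
\ell_{u-v}\ell_{u+v}&=Q^2\ell_u^2+Q^{-2}\ell_v^2-(Q+Q^{-1})^2 .
\end{split}
\end{equation}

Put $X=e^{-i\pi p}$, so that $|X|>1$. For $j\in\ZZ$ let $X_j=Q^{2j}X$ and
\[
m_j=\frac{\big(QX_j-(QX_j)^{-1}\big)^2}{(X_j-X_j^{-1})(X_{j+1}-X_{j+1}^{-1})}.
\]
Define bounded operators on $\ell^2(\ZZ)$ by
\begin{align*}
s_1|j\rangle&=(X_j+X_j^{-1})|j\rangle,\\
s_2|j\rangle&=|j+1\rangle+m_{j-1}|j-1\rangle,\\
s_3|j\rangle&=QX_j|j+1\rangle+(QX_{j-1})^{-1}m_{j-1}|j-1\rangle .
\end{align*}
Direct substitution verifies the relations. Set $\varphi_p(L)=\langle0|L|0\rangle$. Property (i) is clear.

The first relation in \eqref{eq:Farey} gives $\|\ell_{u+v}\|\le\|\ell_u\|\|\ell_v\|+\|\ell_{u-v}\|$. Induction on the Farey tree yields $\|\ell_v\|\le\frac12C^{|v|}$, so $\varphi_p$ is tame.

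Conjugation by the diagonal matrix with consecutive ratios $QX_j$ fixes $s_1$ and sends $s_2$ to $s_3$. It therefore implements the half twist $(a,b)\mapsto(a+b,b)$, and it preserves diagonal entries. This proves (ii). It also lets us assume $a\ge0$ and $b>0$ in (iii).

Expand our operators in monomials $X^{a'}S^{b'}$ as $X\to\infty$, where $S$ is the shift and $X$ now stands for the diagonal operator $(X_j)$. Normalize the monomials as $e_v$, with $e_ue_v=Q^{\det(u,v)}e_{u+v}$. Give $e_{(a',b')}$ the degree $a'-\theta b'$.

We claim that for irrational $\theta$, the operators $\ell_v$ and $e_v+e_{-v}$ have the same leading term. This holds for $s_1,s_2,s_3$, since $m_j=1+O(X^{-2})$. The elements $e_v+e_{-v}$ satisfy the second relation in \eqref{eq:Farey} with a different constant. In that relation the two squares have distinct positive degrees, so the constant does not affect leading terms. Since leading terms multiply, the claim follows by induction.

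Let $v=(a,b)$. Letting $\theta\to a/b$ and $\theta\to\pm\infty$, we see that every monomial of $\ell_v$ has $a'\le ab'/b$ and $|b'|\le b$. The only lattice points with equality in the first bound are $0$ and $\pm v$. By \eqref{eq:Farey}, all monomials of $\ell_v$ are congruent to $v$ modulo $2$, which excludes $0$.

So for $\theta=a/b$ we have $\ell_v=e_v+e_{-v}+(\text{terms of negative degree})$. Then $T_k(\ell_v)=e_{kv}+e_{-kv}+(\text{terms of negative degree})$, and its diagonal entry is $O(X^{-1})$.
\end{proof}

\section{Expansion in conformal blocks}\label{sec:blocks}

From now on $\varphi=\varphi_p$, and $Y_p$ denotes the sum \eqref{eq:Y}.

\begin{prop}\label{prop:blocks}
For $p\notin\RR$, the block $\calF_p$ converges and extends holomorphically to $\tau\in\HH$. There is a holomorphic function $\tilde c$ on $\{\im p>0\}$ such that
\[
Y_p=\calN\sum_{m\in\ZZ}\tilde c(p+2m)\,B_{p+2m}(\tau).
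\]
The series converges absolutely, and locally uniformly in $p$ and $\tau$.
\end{prop}

We first find the monodromy of $F$. Then we merge one upper leg and one lower leg with $z_4$, and solve the resulting equation.

\begin{lemma}\label{lem:mono}
Let $M$ denote continuation of an upper leg once counterclockwise around a circle.
\begin{enumerate}
\item[(i)] If the circle is small, surrounds $z_4$, and does not surround the other upper leg, then $(A^{-1}M+AM^{-1})F=0$.
\item[(ii)] If the circle is isotopic to $s$ and $\alpha$ projects to its outside, then $(A^{-1}M+AM^{-1})F=2\cos(\pi p)F$.
\end{enumerate}
For lower legs, the same holds with $A$ and $A^{-1}$ exchanged.
\end{lemma}

\begin{proof}
Add to the link a horizontal curve just inside the circle and slightly above $\Sigma\times\{0\}$. Apply \eqref{eq:three} where this curve passes the vertical strand at the leg. Take $e_0$ to be the end of that strand coming from the plane.

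Then $\mathsf t_0$ is the link with the added curve. The tangles $\mathsf t_1$ and $\mathsf t_2$ are the links in which the leg has been dragged around the circle counterclockwise and clockwise, respectively. So $A^{-1}M+AM^{-1}$ has the effect of adding the curve.

In case (i) the curve has value $0$. In case (ii) it can be lifted above $\alpha$, and Proposition \ref{prop:phi}(i) applies.
\end{proof}

\begin{lemma}\label{lem:fusion}
As $x_2,x_4\to z_4$, the leading term of $F$ is
\[
(x_2-z_4)^{-1/12}(\bar x_4-\bar z_4)^{-1/12}\,\Psi(x_1,x_3;z).
\]
The function $\Psi$ is M\"obius covariant and satisfies \eqref{eq:BPZ} in $x_1$ and in $\bar x_3$, with the other leg omitted and with weight $-1/32$ at $z_4$. If $x_1,x_3\to z_4$ on the sheet of short arcs, then the coefficient of $(x_1-z_4)^{1/12}(\bar x_3-\bar z_4)^{1/12}$ in $\Psi$ is a fixed nonzero multiple of $Y_p$.
\end{lemma}

\begin{proof}
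We treat the upper legs. The lower legs are then treated in the same way.

Let $\zeta_j=x_j-z_4$. By Lemma \ref{lem:mono}(i), $M^2=e^{-i\pi/3}$. So $\zeta_2^{1/12}F$ is a Laurent series in $\zeta_2^{1/2}$. By Lemma \ref{lem:RSW}, it has finitely many negative terms. The indicial equation of $\calD_2$ is $3\kappa^2-\kappa-2h_\sigma=0$, with roots $-1/12$ and $5/12$. This gives the leading term. Substituting it into $\calD_1F=0$ and into the M\"obius identities replaces $h_\sigma$ at $z_4$ by $h_\sigma-\frac1{12}=-\frac1{32}$.

Now write $\zeta_2=r\zeta_1$. A short arc returns to itself when it is carried around $z_4$. Hence $F=\sum_n\zeta_1^nf_n(r)$, again with finitely many negative terms. The $f_n$ are holomorphic at $r=1$. There $F$ equals its value $F_0$ with $\alpha$ erased, which does not depend on $\zeta_1$. So $f_0(1)=F_0$, and $f_n(1)=0$ for $n\ne0$.

By $\calD_2F=0$, the first nonzero $f_n$ solves a second-order ordinary differential equation with exponents $0$ and $1/3$ at $r=1$. It therefore cannot vanish at $r=1$, so there are no negative terms. For $n=0$ the equation is
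\[
3(r\partial_r)^2f-\frac{1+r}{1-r}\,r\partial_rf-2h_\sigma f=0,
\]
and hence $f_0=F_0\,2^{-1/3}r^{-1/12}(1+\sqrt r)^{1/3}$.

Extract the coefficient of $\zeta_2^{-1/12}$ by integrating twice around the circle $|r|=1/2$. The result is $2^{-1/3}\zeta_1^{1/12}(F_0+O(\zeta_1))$.
\end{proof}

Send the punctures to $0,t,1,\infty$ and write $y$ for $x_1$. The equation for $\Psi$ becomes
\begin{multline}\label{eq:red}
\Big[\frac32\partial_y^2+\Big(\frac1y+\frac1{y-1}\Big)\partial_y+\frac{t(1-t)}{y(y-1)(y-t)}\partial_t\\
-h_\sigma\Big(\frac1{y^2}+\frac1{(y-1)^2}+\frac1{(y-t)^2}\Big)+\frac{3}{16\,y(y-1)}\Big]\Psi=0 .
\end{multline}
Following \cite{FLNO}, set $y=y(u)$ as in \eqref{eq:y} and write $\Psi=g\psi$, where
\[
g=g_0(\tau)\,[y(y-1)(y-t)]^{-1/12}\,\vartheta_1(\pi u)^{-2/3}.
\]
For a suitable nonvanishing holomorphic $g_0$, equation \eqref{eq:red} turns into
\begin{equation}\label{eq:heat}
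\partial_u^2\psi-\frac{8\pi^2}{9}V\psi=\frac{8\pi i}3\partial_\tau\psi,\qquad
V=\sum_{n\ge1}\frac{n(\zeta^n+\tilde\zeta^n)}{1-(\zeta\tilde\zeta)^n}.
\end{equation}
Here $\zeta=e^{2\pi iu}$ and $\tilde\zeta=q^2/\zeta$, and $-4\pi^2V$ equals $\wp(u)$ up to a function of $\tau$.

For completeness, here is the verification. The coefficient of $\partial_\tau$ follows from
\[
y'(u)^2=4\pi^2\vartheta_3^4\,y(y-1)(y-t),\qquad t'(\tau)=i\pi\vartheta_3^4\,t(1-t).
\]
The factor $g$ makes the remaining coefficients elliptic. It turns the exponents at the three half-periods into $0,1$, and those at $u=0$ into $\frac13,\frac23$. So the coefficient of $\partial_u$ is odd and has no poles, and hence vanishes. The potential is $\frac29\wp$ plus a function of $\tau$, which $g_0$ absorbs.

In the strip $0<\im u<\im\tau/2$, the shift $u\mapsto u+1$ runs counterclockwise around $s$. It multiplies $g$ by $A$.

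Let $\Res$ extract the coefficient of $y^{-1/12}$ at $y=\infty$, after continuation from this strip to $u=0$. It is a contour integral over a multiple circle. We need the following continuity property.

\smallskip
\noindent$(*)$ \emph{If solutions of \eqref{eq:heat}, holomorphic in $(u,\tau)$, converge locally uniformly in the strip, then they converge locally uniformly along every path in $u$ that avoids the lattice. In particular, their images under $\Res$ converge.}
\smallskip

To see this, solve \eqref{eq:heat} by Picard iteration in $u$. Along a path of length $L$, the $n$-th iterate gains a factor $L^{2n}/(2n)!$. By Cauchy's estimates in $\tau$, it loses only $C^nn!$.

\begin{lemma}\label{lem:Floquet}
Let $\nu\notin\RR$. Equation \eqref{eq:heat} has a solution
\[
\psi_\nu=\zeta^\nu q^{3\nu^2/2}\sum_{a,b\ge0}f_{ab}\zeta^a\tilde\zeta^b,\qquad f_{00}=1 .
\]
The adjoint equation has a solution $\psi^\vee_\nu$ of the same form, with the prefactor inverted. They have the following properties.
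\begin{enumerate}
\item[(i)] The power series converge on the unit bidisc. On each smaller bidisc they are bounded uniformly in $\operatorname{Re}\nu$.
\item[(ii)] Let $\psi$ be holomorphic near the line $\im u=\im\tau/4$, with $\psi(u+1)=e^{2\pi i\nu}\psi(u)$. On that line,
\[
\psi=\sum_{m\in\ZZ}\psi_{\nu+m}\int\psi\,\psi^\vee_{\nu+m}\,du,
\]
where the integral is over one period.
\item[(iii)] $\Res(g\psi_\nu)=a(\nu)\,t^{-2h_\sigma}\calF_{2\nu}(\tau)$, with $a$ holomorphic and nonvanishing.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The recursion for $f_{ab}$ divides by
\[
d_{ab}=(a-b)^2+2\nu(a-b)-\tfrac43b .
\]
For $(a,b)\ne(0,0)$ we have $|d_{ab}|\ge\min(2|\im\nu|,\frac43)$. For any $R$, the inequality $|d_{ab}|<R$ bounds $|a-b|$, and then leaves boundedly many values of $b$. So the number of such pairs is bounded independently of $\operatorname{Re}\nu$.

Each $f_{ab}$ is a sum over strictly increasing chains in $\mathbb N^2$ ending at $(a,b)$. Each step contributes a coefficient of $\frac29V$ divided by a denominator. Given $r<1$, let $R$ be twice the sum of the coefficients of $\frac29V$ weighted by $r^{a+b}$. A chain meets each small denominator at most once. Hence $\sum|f_{ab}|r^{a+b}\le C\sum_k2^{-k}$. The adjoint equation has denominators $(a-b)^2-2\nu(a-b)+\frac43b$ and is treated in the same way.

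(ii) The integral $\int\psi_{\nu+m}\psi^\vee_{\nu+m'}\,du$ does not depend on $\tau$. It is also a power series in $q$ multiplied by $q^{\frac32((\nu+m)^2-(\nu+m')^2)}$. This exponent is not real unless $m=m'$, so the integral equals $\delta_{mm'}$.

On the line $u\in\tau/4+\RR$, remove the prefactors and take Fourier coefficients. By (i), this turns the two families into bounded operators $U,U^\vee$ on $\ell^2(\ZZ)$. They are holomorphic in $q^{1/2}$ on the unit disc, equal the identity at $0$, and satisfy $U^\vee U=1$. So $UU^\vee=1$ near $0$, and then everywhere by analyticity. This is (ii).

(iii) This is the usual fusion of a degenerate field \cite{BPZ,ILT}. Consider the five-point Virasoro block with the degenerate field at $y$ and internal weights $h(2\nu)$ and $h(2\nu+\frac23)$. It is a formal solution of \eqref{eq:red}, equal to $t^{h(2\nu)-2h_\sigma}y^{\nu+1/6}$ times a power series in $y$ and $t/y$. Such a solution is unique up to a factor, because the denominators in its recursion do not vanish. So it is a multiple of $g\psi_\nu$.

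Its lowest coefficient in $t$ is
\[
y^{\nu+1/6}(1-y)^{-1/12}\,{}_2F_1(\nu+\tfrac16,\nu+\tfrac13;1+2\nu;y).
\]
Up to a phase, $\Res$ of this function is $\Gamma(1+2\nu)\Gamma(\frac16)\big/\Gamma(\nu+\frac13)\Gamma(\nu+\frac56)$, which is not zero.

The higher coefficients are obtained by inserting descendants in the Verma module of weight $h(2\nu)$. After applying $\Res$, these insertions obey the Ward identities of a three-point vertex with weight $h_\sigma$ at $\infty$. Thus we obtain the coefficients of $\calF_{2\nu}$, multiplied by the same constant. The iteration used for $(*)$ applies equally to \eqref{eq:red} on a small disc in $t$. It shows that $\Res$ may be computed coefficient by coefficient, and that the result is holomorphic on $\HH$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:blocks}]
The first assertion is contained in Lemma \ref{lem:Floquet}(iii).

Let $u,u'$ be the elliptic coordinates of $x_1,x_3$, and write $\Psi=g(u)\overline{g(u')}\,\psi$. Then $\psi$ solves \eqref{eq:heat} in $(u,\tau)$ and the conjugate equation in $(\bar u',\bar\tau)$. By Lemma \ref{lem:mono}(ii), it is a sum of four such solutions, each having multiplier $e^{\pm i\pi p}$ under $u\mapsto u+1$ and multiplier $e^{\pm i\pi p}$ under $u'\mapsto u'+1$.

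Expand each of them in both variables by Lemma \ref{lem:Floquet}(ii):
\begin{equation}\label{eq:double}
\psi=\sum_{\nu,\nu'\in\pm p/2+\ZZ}c_{\nu\nu'}\,\psi_\nu(u,\tau)\,\overline{\psi_{\bar\nu'}(u',\tau)} .
\end{equation}
The coefficients are pairings with solutions of the two adjoint equations. So $\partial_\tau c_{\nu\nu'}=\partial_{\bar\tau}c_{\nu\nu'}=0$, and they are constants, holomorphic in $p$.

Evaluating the pairing at $\tau=i\ve$ gives, for every $\ve>0$,
\[
|c_{\nu\nu'}|\le C_\ve\exp\big(2\pi\ve(|\nu|^2+|\nu'|^2)\big).
\]
On the other hand, $|q^{3\nu^2/2}|=\exp\big(-\frac{3\pi}2\im\tau\,|\nu|^2+O(|\nu|)\big)$. Hence \eqref{eq:double} converges absolutely and locally uniformly, even when its two factors are given independent values of $\tau$.

By $(*)$ we may apply $\Res$ term by term in both variables. Lemmas \ref{lem:fusion} and \ref{lem:Floquet}(iii), together with $\calF_{-p}=\calF_p$, give
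\begin{equation}\label{eq:mm}
\frac{Y_p}{4C_2^2|(z_1-z_2)(z_3-z_4)|^{-2\Delta}}=\sum_{m,m'}c_{mm'}(p)\,\calF_{p+2m}(\tau)\calF_{p+2m'}(-\bar\tau).
\end{equation}

The weights $h(p+2m)$ have distinct imaginary parts, and their real parts tend to $+\infty$. So the coefficients of such a series are determined by its sum, as one sees from the leading terms when $q\to0$.

By Proposition \ref{prop:phi}(ii), the left side of \eqref{eq:mm} is invariant under $\tau\mapsto\tau+2$. This shift multiplies the $(m,m')$ term by $e^{2\pi i(h(p+2m)-h(p+2m'))}$, whose modulus differs from $1$ when $m\neq m'$. Thus $c_{mm'}=0$ for $m\ne m'$.

Periodicity in $p$ gives $c_{mm}(p)=\tilde c(p+2m)$, where $\tilde c=c_{00}$. Finally,
\[
4C_2^2|(z_1-z_2)(z_3-z_4)|^{-2\Delta}=\calN\,|t|^{-5/36}|1-t|^{5/72}.\qedhere
\]
\end{proof}

\section{The structure constant}\label{sec:constant}

\begin{prop}\label{prop:c}
The function $\tilde c$ equals the function $c$ of \eqref{eq:c}.
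\end{prop}

By analyticity it suffices to consider $p\in i(0,\infty)$. Then
\[
w=2\cos\pi p>2,\qquad\lambda=-2h(p)>0,
\]
so all weights are positive. We will compare the term $m=0$ of Proposition \ref{prop:blocks} with \eqref{eq:ACSW}.

For a simply connected domain $U\subset\CC$ containing $0$ and $a$, let $D_U(a)=\langle X\rangle_{0,a}$. Here $X=w^n$ if $n$ loops of $U$ surround both points and none surrounds just one, and $X=0$ otherwise. For rough $U$ this is defined by conformal covariance. Write $\CR(U)$ for the conformal radius at $0$. Fix a smooth $\chi\ge0$, supported in $[1,2]$, with integral $1$.

\begin{lemma}\label{lem:renewal}
The quantity
\[
H(U)=\CR(U)^{-\lambda}\int\chi(a)\,a^{\lambda+2\Delta}D_U(a)\,da
\]
is bounded for $\CR(U)\ge100$, and it tends to a limit $H_\infty$ as $\CR(U)\to\infty$.
\end{lemma}

\begin{proof}
Let $U=U_0\supset U_1\supset\cdots$ be the components containing $0$ inside the successive loops around $0$, and let $\rho_j=\CR(U_j)$. By \eqref{eq:SSW}, $w^j\rho_j^\lambda$ is a martingale. Let $\tilde\EE$ denote the law tilted by it. Under this law, $\log\rho_j$ is again a random walk whose steps have a density and a finite mean.

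Let $a\in[\frac12,3]$. Configurations with $\rho_0\ge100>\rho_1$ contribute $O(1)$ to $D_U(a)$. Indeed, every loop around both points then comes within distance $100$ of $0$. So the number of these loops is bounded by a crossing count as in \eqref{eq:dom}.

Decompose according to the last $j$ with $\rho_j\ge100$. This gives
\[
D_U(a)\le C\sum_jw^j\,\PP(\rho_j\ge100)=C\rho_0^\lambda\sum_j\tilde\EE\big[\rho_j^{-\lambda};\rho_j\ge100\big]\le C'\rho_0^\lambda .
\]
So $H$ is bounded.

Let $G(\rho)$ be the value of $H$ for the disc of radius $\rho$ about $0$. By Koebe's distortion theorem, the map from $U$ to the disc of radius $\CR(U)$ is within $O(1/\CR(U))$ of the identity in $C^1$ on $B(0,3)$. Changing variables in the integral gives
\[
H(U)=G(\CR(U))+O(1/\CR(U)).
\]

Fix a large $M$ and let $J$ be the first $j$ with $\rho_j\le M$. The Markov property and the bounds above give
\[
H(U)=\tilde\EE\big[H(U_J);\rho_J\ge100\big]+O(M^{-\lambda})=\tilde\EE\big[G(\rho_J);\rho_J\ge100\big]+o(1).
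\]
The last error tends to $0$ as $M\to\infty$, uniformly in $\rho_0>M$, because the overshoot is tight. As $\rho_0\to\infty$, the law of $\rho_J$ converges in total variation by the renewal theorem. So $H(U)$ converges.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:c}]
Place the points at $(z_1,z_2,z_3,z_4)=(\infty,R,a,0)$, with $a\in[1,2]$ and $R\to\infty$. Then $t=a/R$. As usual, we use the coordinate $1/z$ at $\infty$. Let
\[
W=Z_\emptyset+\sum_{k\ge1}w^kZ_k(s).
\]

A multicurve $\ell_{(a',b)}^k$ crosses a fixed annulus around $0$ and $a$ at least $2k|b|$ times. By Proposition \ref{prop:phi}(ii) and the argument for \eqref{eq:dom}, it follows that $Y_p-W=O(1)$. In Proposition \ref{prop:blocks}, the term $m=0$ dominates as $t\to0$. Hence
\begin{equation}\label{eq:W1}
W=4C_2^2\,\big(\tilde c(p)+o(1)\big)\,a^{-\lambda-2\Delta}R^\lambda .
\end{equation}

Let $\lambda_1,\lambda_2\downarrow-\Delta$ in \eqref{eq:ACSW}. By Lemma \ref{lem:arm}, the residue is a constant multiple of
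\[
\big\langle\CR(\ell_3,z_3)^\lambda\big\rangle_{z_1,z_2}=K(\lambda)\,|z_1-z_2|^{-\lambda-2\Delta}\,|z_1-z_3|^\lambda|z_2-z_3|^\lambda .
\]
Here no loop is allowed to separate $z_1$ from $z_2$. So $K(0)=2C_2$, and
\[
K(\lambda)=\text{const}\cdot\mathfrak n(\lambda)\,\hat\Upsilon(P)^2\prod_\pm\hat\Upsilon\Big(\frac1{2\beta}\pm P\Big),\qquad P=\frac p{2\beta}.
\]

Let $U$ be the component containing $0$ of the complement of the outermost loop separating $0$ from $R$ and $\infty$. Then $\CR(U)=RY$, where $Y\le4$ and the law of $Y>0$ does not depend on $R$.

If $\CR(U)\ge100$, this loop is isotopic to $s$, and all other separating loops lie in $U$. Configurations with $\CR(U)<100$ contribute $O(1)$ to $W$, as in the proof of Lemma \ref{lem:renewal}. Thus
\[
W=w\,\big\langle D_U(a);\ \CR(U)\ge100\big\rangle_{R,\infty}+O(1).
\]
Integrate against $\chi(a)a^{\lambda+2\Delta}$ and use Lemma \ref{lem:renewal}. Comparing with \eqref{eq:W1} gives
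\begin{equation}\label{eq:W2}
K(0)^2\,\tilde c(p)=wH_\infty K(\lambda).
\end{equation}

To find $H_\infty$, consider the nested loops $\ell^0,\ell^1,\dots$ that separate $\infty$ from $0$ and $a$, starting from the one nearest to $0$ and $a$. Let $\ell^J$ be the first of them that also separates $\infty$ from $R$. The martingale $w^j\CR(\ell^j,\infty)^\lambda$ may be stopped at $J$, because $J$ is finite under the tilted law. This gives
\[
K(\lambda)a^{-\lambda-2\Delta}=\big\langle w^J\CR(\ell^J,\infty)^\lambda\big\rangle_{0,a}.
\]

The index $J$ is the number of loops separating $\{0,a\}$ from $\{R,\infty\}$, and $\CR(\ell^J,\infty)\le4/R$. If $\CR(U)\ge100$, then $\ell^J$ is the outermost loop $\ell_\infty$ separating $\infty$ from $0$ and $R$. So the right side equals
\[
w\,\EE\big[\CR(\ell_\infty,\infty)^\lambda D_U(a);\ \CR(U)\ge100\big]+O(R^{-\lambda}).
\]
Integrating as before, and using \eqref{eq:ACSW}, we obtain $K(\lambda)=wH_\infty C(\lambda,\lambda,0)$. With \eqref{eq:W2},
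\[
\tilde c(p)=\frac{K(\lambda)^2}{K(0)^2\,C(\lambda,\lambda,0)} .
\]

The right side equals $1$ at $\lambda=0$, which corresponds to $p=1/3$. The function $\mathfrak n$ cancels, leaving
\[
\tilde c(p)=\text{const}\cdot\frac{\hat\Upsilon(P)^4\prod_\pm\hat\Upsilon(\frac1{2\beta}\pm P)^2}{\prod_\pm\hat\Upsilon\big(\frac12(\beta-\beta^{-1})\pm2P\big)} .
\]

Insert \eqref{eq:Ups}, and replace $r$ by $r/2$ in the contribution of the denominator. By Frullani's formula, this substitution produces the term $-8P^2\log2$. After rescaling the integration variable, we get
\[
\log\tilde c(p)=\text{const}-3p^2\log2-\int_0^\infty(\cosh3pr-1)\Big(\frac1{\cosh r}-\frac2{2\cosh r+1}\Big)\frac{dr}r .
\]
The last bracket equals
\[
\frac{2(e^{-r}-e^{-3r})}{1-e^{-4r}}-\frac{2(e^{-r}-e^{-2r})}{1-e^{-3r}},
\]
and
\[
\int_0^\infty\frac{2e^{-jr}(\cosh xr-1)}{1-e^{-nr}}\frac{dr}r=\log\frac{\Gamma(\frac{j+x}n)\Gamma(\frac{j-x}n)}{\Gamma(j/n)^2}.
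\]
This gives \eqref{eq:c} up to a constant. The constant in \eqref{eq:c} is the one for which $c(1/3)=1$.
\end{proof}

\section{Proof of the main theorems}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{thm:loops}]
Let $J_k(s)$ and $J_0$ be the left sides of \eqref{eq:Jk} and \eqref{eq:J0}, and define $J_k(\ell)$ in the same way for every $\ell$. Expanding powers in Chebyshev polynomials gives
\[
Y_p=J_0+\sum_\ell\sum_{k\ge1}J_k(\ell)\,\varphi_p(T_k(\ell)).
\]
By \eqref{eq:summable}, this converges locally uniformly in $p$.

We have $\varphi_p(T_k(s))=e^{i\pi kp}+e^{-i\pi kp}$. For $\ell\ne s$, Proposition \ref{prop:phi}(iii) shows that $\varphi_p(T_k(\ell))$ is a power series in $e^{i\pi p}$ without constant term. Hence, for $k\ge0$,
\[
\frac12\int_i^{2+i}e^{i\pi kp}\,Y_p\,dp=
\begin{cases}J_k(s),&k\ge1,\\ J_0,&k=0.\end{cases}
\]
Insert Propositions \ref{prop:blocks} and \ref{prop:c}. The sum over $m$ unfolds the integral to the line $\RR+i$, and the resulting integral converges absolutely. This gives $\calN\,\calI[e^{i\pi kp}](\tau)$.
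\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The classes $\ell$ are the images under $y$ of the lines in the primitive directions of $\ZZ+\tau\ZZ$. They therefore correspond bijectively to $\gamma\in\Gamma_\infty\backslash SL_2(\ZZ)$. The class $\ell_\gamma$ separates $z_1,z_2$ from $z_3,z_4$ exactly when $\gamma\in\Gamma_0(2)$. Changing the basis of the lattice only permutes the points, and $\calN$ is symmetric. So Theorem \ref{thm:loops} gives
\[
J_k(\ell_\gamma)=\calN\,\calI[e^{i\pi kp}](\gamma\tau).
\]

Inverting the Chebyshev expansion, we have for every $w\in\CC$
\begin{equation}\label{eq:invert}
\begin{split}
\sum_{k\ge1}w^kZ_k(\ell)&=\sum_{k\ge1}J_k(\ell)\big(T_k(w)-T_k(0)\big),\\
Z_\emptyset&=J_0+\sum_\ell\sum_{k\ge1}J_k(\ell)\,T_k(0).
\end{split}
\end{equation}
All these sums converge absolutely by \eqref{eq:summable}.

Two points lie in the same cluster exactly when no loop separates them, and the colour changes across each loop. By the symmetry between the colours,
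\[
2P(1234)=Z_\emptyset,\qquad 2P(12|34)=\sum_{\gamma\in\Gamma_\infty\backslash\Gamma_0(2)}\ \sum_{j\ge1}Z_{2j}(\ell_\gamma).
\]

Take the even part of the first line of \eqref{eq:invert} at $w=1$. We have $T_{2j}(1)=2\cos(2\pi j/3)$ and $T_{2j}(0)=2(-1)^j$, while $T_k(0)=0$ for odd $k$. It remains to sum two geometric series on the line $\im p=1$:
\begin{align*}
\sum_{j\ge1}2(-1)^je^{2\pi ijp}&=-1-i\tan\pi p,\\
\sum_{j\ge1}\Big(2\cos\frac{2\pi j}3-2(-1)^j\Big)e^{2\pi ijp}&=\frac{-i\tan\pi p}{1+2\cos2\pi p}.
\end{align*}
These are the kernels in Theorem \ref{thm:main}.
\end{proof}

\end{document}
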